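\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
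\newtheorem*{mt}{Main Theorem}
\newtheorem*{theoA}{Theorem~\ref{thm:saddle}}
\newtheorem*{theoB}{Theorem~\ref{thm:CR}}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Volume renormalization and local contact invariants]{ACH volume renormalization, the range of the log term, and the vanishing of local contact invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L(J)$ be the log term coefficient in the volume expansion of an approximately Einstein ACH (asymptotically complex hyperbolic) metric whose boundary is a closed contact manifold with partially integrable almost CR structure $J$. We prove that on every closed contact manifold of dimension at least five $L$ takes every real value, and that it changes sign arbitrarily near every integrable structure.

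We then determine all local invariants whose integral is independent of $J$: each is a constant plus a divergence. Hence a contact invariant given by the integral of a local invariant always vanishes, which answers a question of Seshadri. An analogous theorem holds for integrable CR structures.

It follows that, in all dimensions, the eta function of the Rumin complex is regular at zero and the Rumin--Seshadri invariant $\kappa(0)$ vanishes.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{S}, Seshadri associated a number $L$ to a closed contact manifold $(M^{2n+1},H)$ with a partially integrable almost CR structure $J$. It is the coefficient of the logarithm in the volume expansion of an approximately Einstein ACH metric with boundary $M$. The main theorem of~\cite{S} asserts that $L$ depends only on $H$. That paper leaves open whether $L$ can be nonzero, and ends by asking whether every contact invariant obtained by integrating a local invariant of $(\theta,J)$ must vanish, where $\theta$ is a contact form.

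For $n=1$ one has $L=0$. For $n\geq2$, later work showed that the assertion of~\cite{S} does not hold as stated. Matsumoto~\cite{M14} found a tensor $\OO_{\al\be}$ that obstructs the Einstein equation one order earlier than is claimed in~\cite{S}. The coefficient $L$ remains well defined. He identified it with the total CR $Q$-curvature, proved that its gradient is $\OO_{\al\be}$, and deduced that its zero set is nowhere dense~\cite{M16}. Marugame~\cite{Mar} proved that $L=0$ for all integrable $J$. At the round sphere the Hessian of $L$ is semidefinite, with a kernel larger than the space of integrable directions; see Hirachi~\cite{H}.

These results do not determine the values of $L$, or even whether it can change sign. Nor do they say whether $L$, after adding local terms, or any other local integral can give a nonzero contact invariant. We settle both problems. Write $\varpi=\theta\wedge(d\theta)^n$, and let $\JJ$ be the space of partially integrable almost CR structures on $(M,H)$. Local invariants are defined in Definition~\ref{df:local}. They include all the TWT (Tanaka--Webster--Tanno) invariants of~\cite{S}.

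\begin{mt}
Let $(M,H)$ be a closed cooriented contact manifold of dimension $2n+1$.

\emph{(i)} If $n\geq2$, then $L\colon\JJ\to\R$ is surjective. More precisely, given $J\in\JJ$, a nonempty open set $U$ and $\ell\in\R$, there are $J'\in\JJ$ with $L(J')=\ell$ that agree with $J$ outside $U$ and are arbitrarily $C^0$-close to $J$.

\emph{(ii)} Let $n\geq1$ and let $I$ be a local invariant. Suppose that, for one contact form $\theta$ on $M$, the integral $\int_MI\varpi$ is independent of $J\in\JJ$. Then there are a constant $c$ and a vector-valued local invariant $X$ such that
\[
I=c+\Div X
\]
for all $(\theta,J)$ on all contact manifolds of dimension $2n+1$. In particular, a contact invariant given by the integral of a local invariant vanishes on every closed contact manifold.
\end{mt}

Part (ii) answers Seshadri's question. It is the contact counterpart of Gilkey's theorem~\cite{Gi} on Singer's conjecture, and it requires neither independence of $\theta$ nor any homogeneity or polynomiality of $I$. The closest earlier result known to us is Boutet de Monvel's theorem~\cite{B06} that one particular invariant, the logarithmic trace of the Szeg\H{o} projector, vanishes. In \S\ref{sec:remarks} we apply (ii) to the invariants of Biquard--Herzlich--Rumin, Rumin--Seshadri and Ponge.

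The difficulty in (i) is to produce both signs, since the Hessian at the sphere detects only one. We prove the following.

\begin{theoA}
Let $n\geq2$ and let $J\in\JJ$ be integrable. For any nonempty open set $U$, every $C^\infty$ neighbourhood of $J$ contains structures with $L>0$ and structures with $L<0$ that agree with $J$ outside $U$. If $J$ is not spherical, the Hessian of $L$ at $J$ has infinite index and infinite coindex.
\end{theoA}

Thus the round sphere is not a local extremum of $L$, although its Hessian is semidefinite. The proof has two steps. In \S\ref{sec:einstein} we factorize the linearized obstruction tensor over a Ricci-flat K\"ahler base. In \S\ref{sec:range} we test it on concentrated deformations that are null for the flat Hessian, and find that the Chern--Moser tensor decides the sign. Factorizations of this type go back to Graham~\cite{Gr}; see Matsumoto~\cite{M16} for the obstruction tensor on the Heisenberg group and Takeuchi~\cite{T} for scalar operators on Sasakian $\eta$-Einstein manifolds.

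For (ii) we reduce the problem to the cohomology of a Lie algebra of formal vector fields; see \S\S\ref{sec:formal}--\ref{sec:proof}. The link between that cohomology and invariant variational bicomplexes is due to Anderson--Pohjanpelto~\cite{AP}; Ferreiro P\'erez~\cite{FP} uses it for Riemannian metrics. The same method applies when only integrable structures are allowed.

\begin{theoB}
Let $I$ be a local invariant of integrable pseudohermitian structures. Suppose that $\int I\varpi$ has the same value for all closed strictly convex hypersurfaces in $\C^{n+1}$ and all contact forms on them. Then $I=\Div X$, for a vector-valued local invariant $X$, on every locally embeddable strictly pseudoconvex CR manifold of dimension $2n+1$. In particular, if $n\geq2$ then $\int I\varpi=0$ on every closed strictly pseudoconvex CR manifold.
\end{theoB}

Marugame's theorem is the case in which $I$ is the CR $Q$-curvature.

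\textit{Notations and conventions.} We put $N=2n+1$. Greek indices run over $1,\dots,n$ and Latin indices over $0,\dots,n$. Repeated indices refer to a unitary frame and are summed. Divergences are taken with respect to $\varpi$. All objects are $C^\infty$.

\section{Contact manifolds and the log term coefficient}
\label{sec:prelim}

\subsection{Local invariants}
Let $\theta$ be a positive contact form with Reeb field $T$. A \emph{partially integrable almost CR structure} is a complex structure $J$ on $H$ for which $h=\frac12d\theta(\cdot,J\cdot)$ is a Riemannian metric on $H$. These are the sections of a bundle with fibre $Sp(2n,\R)/U(n)$. The fibre is a symmetric space of noncompact type, so any two structures are joined by a canonical fibrewise geodesic. We measure $C^0$ distances in this fibre. A tangent vector to $\JJ$ at $J$ is a symmetric tensor $\psi_{\al\be}$; to first order it moves a unitary frame $Z_\al$ of $H^{1,0}$ to $Z_\al+\eps\psi_{\al\be}Z_{\bar\be}$.

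The flat model is the Heisenberg group $\R^N=\C^n\times\R$, with
\[
\theta_0=dt+i(z^\al d\bar z^\al-\bar z^\al dz^\al)
\]
and the structure $J_0$ induced by the embedding $e_0(z,t)=(z,t+i|z|^2)$. The group $K=U(n)$ preserves $(\theta_0,J_0)$. A \emph{Darboux chart} is a chart in which $\theta=\theta_0$.

\begin{df}
\label{df:local}
A \emph{local invariant} assigns a function $I(\theta,J)$ to each $(M^N,\theta,J)$. It must commute with restriction to open sets and with isomorphisms, and in a Darboux chart its value at a point must be a smooth function of a finite jet of $J$ there. Vector-valued local invariants are defined in the same way. We call $I$ \emph{critical} if $I\varpi$ is unchanged when $\theta$ is multiplied by a positive constant.
\end{df}

The dilations $(z,t)\mapsto(rz,r^2t)$ show that $I(\theta_0,J_0)=0$ when $I$ is critical.

\subsection{Approximately Einstein ACH metrics}
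Put $\Ein=\Ric+2(n+2)g$ and $\rho=e^{-s}$. We take components of tensors on $M\times(s_0,\infty)$ in the frame $\partial_s,\rho^2T,\rho Z_\al,\rho Z_{\bar\al}$, and require them to be smooth in $\rho$ up to $\rho=0$. A tensor is \emph{tangential} if it has no $\partial_s$ components. An ACH metric in \emph{normal form} is $g=ds^2+g_s$, where $g_s$ is tangential and
\[
g_s=e^{4s}\theta^2+e^{2s}h+O(\rho).
\]
We use the following results of Matsumoto~\cite{M14,M16}. His normalizations differ from ours by constant factors.

\begin{enumerate}
\item[(M1)] There is a normal form metric with $\Ein=O(\rho^{2n+2})$ and $\operatorname{tr}\Ein=O(\rho^{2n+3})$. Its Taylor coefficients of order at most $2n+1$ are determined by the first condition and are universal expressions in $(\theta,J)$.
\item[(M2)] Adding $\rho^mb$ to a normal form metric, with $b$ tangential and $m\geq1$, changes $\Ein$ and its linearization by $\rho^m\II_m(b|_M)+O(\rho^{m+1})$. The linear bundle map $\II_m$ is injective for $m\leq2n+1$, and $\II_m(b)_{\al\be}$ is a constant multiple of $m(m-2n-2)b_{\al\be}$.
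\item[(M3)] The obstruction tensor $\OO_{\al\be}=\rho^{-2n-2}\Ein_{\al\be}|_M$ is a universal polynomial in the Tanaka--Webster data. It vanishes if $J$ is integrable.
\item[(M4)] The log term coefficient $L$ in the volume expansion of $g$ is independent of $\theta$. It equals $\int_MQ\varpi$, where the critical local invariant $Q$ is a nonzero constant multiple of CR $Q$-curvature. For $n\geq2$ its first variation is $c_n\int_M\Re\langle\OO,\psi\rangle\varpi$, with $c_n$ a nonzero real constant.
\end{enumerate}

An integrable $J$ is therefore a critical point, and $L(J)=0$ by~\cite{Mar}. If $\OO^\bullet$ is the linearization of $\OO$ at $J$, the Hessian there is
\begin{equation}
\label{eq:hess}
\Hess(\psi)=c_n\int_M\Re\langle\OO^\bullet\psi,\psi\rangle\varpi .
\end{equation}

\section{Linearized Einstein equation and obstruction tensor}
\label{sec:einstein}

This section is local. Let $\Phi$ be a potential for a Ricci-flat K\"ahler metric on an open subset of $\C^n$. Consider the hypersurface $\Im w=\Phi(z)$, with coordinates $z$ and $t=\Re w$ and contact form $\theta=dt+i(\bar\partial\Phi-\partial\Phi)$. Then $T=\partial_t$. If $\theta^\al$ is a unitary coframe for $\Phi_{\al\bar\be}$, then $d\theta=2i\theta^\al\wedge\bar\theta^\al$ and $h=2\theta^\al\bar\theta^\al$. The Tanaka--Webster connection $\nabla$ has the connection forms $\omega_\be{}^\al$ and the curvature $R$ of the K\"ahler metric.

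Put $\tau=-i\nabla_T$. It commutes with $\nabla_\al$ and $\nabla_{\bar\al}$, and
\begin{equation}
\label{eq:comm}
[\nabla_{\bar\al},\nabla_{\bar\be}]=0,\qquad
[\nabla_\ga,\nabla_{\bar\delta}]u_\al=-R_{\al\bar\be\ga\bar\delta}u_\be+2\delta_{\ga\delta}\tau u_\al .
\end{equation}
For a symmetric tensor $u_{\al\be}$ set
\[
(Ru)_{\al\be}=R_{\al\bar\ga\be\bar\delta}u_{\ga\delta},\qquad
\Box u=-2\nabla_\ga\nabla_{\bar\ga}u+2Ru .
\]
We call $u$ \emph{divergence-free} if $\nabla_{\bar\al}u_{\al\be}=0$.

\begin{lem}
\label{lem:div}
The commuting operators $\Box$ and $\tau$ preserve divergence-free symmetric tensors.
\end{lem}
\begin{proof}
This is clear for $\tau$. If $u$ is divergence-free, then \eqref{eq:comm} and Ricci-flatness give
\[
\nabla_{\bar\ga}(\nabla_\al u_{\ga\be}-\nabla_\ga u_{\al\be})=\tfrac12\Box u_{\al\be}+2(n-1)\tau u_{\al\be}.
\]
The bracket is skew in $\al,\ga$, so $\nabla_{\bar\al}$ annihilates the left-hand side.
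\end{proof}

\begin{prop}
\label{prop:product}
There is a nonzero real constant $c_n'$ such that, on any open set where $\psi$ is divergence-free,
\[
\OO^\bullet\psi=c_n'\prod_{j=0}^n\bigl(\Box+4(j-1)\tau\bigr)\psi .
\]
\end{prop}
\begin{proof}
Let $g=ds^2+e^{4s}\theta^2+e^{2s}h$ and $x=e^{-2s}$. Put
\[
\vartheta=e^{2s}\theta,\qquad\eta^0=(ds+i\vartheta)/\sqrt2,\qquad\eta^\al=e^s\theta^\al,
\]
so that $g=2\eta^j\bar\eta^j$. The structure equations $d\eta^j=\eta^k\wedge\pi_k{}^j$ are solved by the skew-Hermitian matrix
\begin{equation}
\label{eq:LC}
\pi_\be{}^\al=\omega_\be{}^\al+i\vartheta\delta_{\be\al},\quad
\pi_0{}^\al=\sqrt2\,\eta^\al,\quad
\pi_\al{}^0=-\sqrt2\,\bar\eta^\al,\quad
\pi_0{}^0=2i\vartheta .
\end{equation}
Hence $g$ is K\"ahler, with Levi-Civita connection $D\eta^j=-\pi_k{}^j\otimes\eta^k$. Differentiating \eqref{eq:LC} gives the curvature
\begin{equation}
\label{eq:curv}
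R^g_{j\bar kl\bar m}=xR_{j\bar kl\bar m}-2(\delta_{jk}\delta_{lm}+\delta_{jm}\delta_{lk}),
\end{equation}
where components of $R$ with an index $0$ are zero. In particular $\Ein(g)=0$.

Let $S=u_{\al\be}\eta^\al\otimes\eta^\be$, where $u$ depends on $s$ and is symmetric and divergence-free for each $s$. By \eqref{eq:LC},
\begin{multline*}
DS=(ds\,\partial_su_{\al\be}+\nabla u_{\al\be}-2i\vartheta u_{\al\be})\otimes\eta^\al\otimes\eta^\be\\
-\sqrt2\,u_{\al\be}\,\eta^\al\otimes(\eta^0\otimes\eta^\be+\eta^\be\otimes\eta^0).
\end{multline*}
So $\sigma=S+\bar S$ is trace-free and divergence-free for $g$. For such tensors the linearized Einstein tensor is given by $2\Ein^\bullet(\sigma)=D^*D\sigma-2\mathring R\sigma$; see~\cite[1.174 and Ch.~12]{Be}. Here $(\mathring RS)_{jk}=-R^g_{j\bar lk\bar m}S_{lm}$, so $\mathring R$ acts on $u$ as $4-xR$ by \eqref{eq:curv}.

We compute $-D^*DS$ direction by direction. The $s$-direction contributes $\partial_s^2+(2n+2)\partial_s$, and the direction of $xT$ contributes $(x\nabla_T-2i)^2$. Horizontally, $D_\ga=e^{-s}\nabla_\ga+A_\ga$ and $D_{\bar\ga}=e^{-s}\nabla_{\bar\ga}+A_{\bar\ga}$, where
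\[
A_\ga\eta^\al=-\sqrt2\,\delta_{\ga\al}\eta^0,\qquad A_{\bar\ga}\eta^0=\sqrt2\,\eta^\ga,\qquad A_\ga\eta^0=A_{\bar\ga}\eta^\al=0 .
\]
Thus $A_{\bar\ga}S=0$ and $A_{\bar\ga}A_\ga S=-4S$. The remaining cross term $2e^{-s}A_\ga\nabla_{\bar\ga}S$ vanishes because $u$ is divergence-free. The horizontal contribution is therefore
\[
x(\nabla_\ga\nabla_{\bar\ga}+\nabla_{\bar\ga}\nabla_\ga)-4=x(2\nabla_\ga\nabla_{\bar\ga}-2n\tau)-4 .
\]
Adding up, we find $-2\Ein^\bullet(\sigma)=(\mathcal Pu)_{\al\be}\eta^\al\otimes\eta^\be+\text{conjugate}$, where
\[
\mathcal P=4x\partial_x(x\partial_x-n-1)-x^2\tau^2-x\bigl(\Box+(2n-4)\tau\bigr).
\]
On formal power series in $x$,
\[
e^{x\tau/2}\,\mathcal P\,e^{-x\tau/2}=4x\partial_x(x\partial_x-n-1)-x\bigl(\Box+4\tau(x\partial_x-1)\bigr).
\]
Define $v_0=-2\psi$ and
\[
4k(k-n-1)v_k=\bigl(\Box+4(k-2)\tau\bigr)v_{k-1},\qquad1\leq k\leq n .
\]
Let $u$ be the Taylor polynomial of degree $n+1$ of $e^{-x\tau/2}\sum_{k\leq n}v_kx^k$. It is divergence-free by Lemma~\ref{lem:div}, and
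\begin{equation}
\label{eq:rem}
\mathcal Pu=-x^{n+1}\bigl(\Box+4(n-1)\tau\bigr)v_n+O(x^{n+2}).
\end{equation}
The coefficient of $x^{n+1}$ is a nonzero real multiple of the product in the statement.

It remains to identify this coefficient with $\OO^\bullet\psi$. Let $J_\eps$ be tangent to $\psi$, and let $g_\eps$ be the metrics of (M1) truncated after order $2n+1$. By (M2) the truncation does not affect $\OO$, and by (M1) we have $g_0=g$. Let $\dot g$ be the derivative of $g_\eps$ at $\eps=0$. The variation of $h$ has $(\al\be)$ component $-2\psi_{\al\be}$ and no Hermitian part, so the tangential tensor $\dot g-\sigma$ is $O(\rho)$. Both $\Ein^\bullet(\dot g)$ and $\Ein^\bullet(\sigma)$ are $O(\rho^{2n+2})$. Induction using the injectivity of $\II_m$ gives $\dot g-\sigma=O(\rho^{2n+2})$. By the last assertion of (M2), the $(\al\be)$ components of $\rho^{-2n-2}\Ein^\bullet(\dot g)$ and $\rho^{-2n-2}\Ein^\bullet(\sigma)$ agree on $M$. Since $\Ein(g)=0$, the first is $\OO^\bullet\psi$. The second is given by \eqref{eq:rem}.
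\end{proof}

\section{Second variation and the range of $L$}
\label{sec:range}

In this section $n\geq2$, except in Lemma~\ref{lem:insert}, which holds for all $n$.

\begin{prop}
\label{prop:indef}
Let $J\in\JJ$ be integrable, with Chern--Moser tensor nonzero at $p$. Then $\Hess$ takes both signs on deformations supported in any given neighbourhood of $p$.
\end{prop}
\begin{proof}
The CR manifold $M$ is locally embeddable~\cite{B75}. Give $z$ weight one and $t$ weight two. By~\cite{CM}, $M$ is near $p$ a graph $\Im w=G(z,t)$, where
\[
G=|z|^2+F(z,\bar z)+(\text{terms of weight}\geq5)
\]
and $F$ is a nonzero real harmonic polynomial of bidegree $(2,2)$.

\emph{A Ricci-flat model.} Since $F$ is harmonic, $|z|^2+F$ solves $\det(\Phi_{\al\bar\be})=1$ up to $O(|z|^4)$. The hyperplane $\Re z^n=0$ is noncharacteristic. The Cauchy--Kovalevskaya theorem gives an exact solution $\Phi$ near $0$ with the same Cauchy data, and comparison of Taylor coefficients gives $\Phi=|z|^2+F+O(|z|^6)$. Its curvature at $0$ is $-F_{\al\bar\be\ga\bar\delta}$. Hence $R(0)$ is a nonzero Hermitian operator on symmetric matrices, and its trace $R_{\al\bar\al\be\bar\be}$ is zero. So it has eigenvalues of both signs. Fix a symmetric matrix $c_{\al\be}$ with $\langle R(0)c,c\rangle\neq0$; either sign can be arranged.

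\emph{Test tensors.} Put $G_\eps=\eps^{-2}G(\eps z,\eps^2t)$ and $\Phi_\eps=\eps^{-2}\Phi(\eps z)$. Dilation identifies the graphs of $G_\eps$ and $G$ as CR manifolds. Choose $0\neq a\in C_c^\infty((1,2))$ and let
\[
f(w)=\int a(\lambda)e^{i\lambda w}\,d\lambda .
\]
This entire function decays rapidly, with all its derivatives, on $\Im w\geq0$. Let $\zeta(z,t)$ be a cutoff with small support that equals $1$ near $0$. Define
\[
\psi^\eps=\zeta(\eps z,\eps^2t)\,f\bigl(t+i\Phi_\eps(z)\bigr)\,c_{\al\be}\,dz^\al\otimes dz^\be .
\]
On its support $\Phi_\eps\geq|z|^2/2$, and each derivative of $\Phi_\eps$ has a polynomial bound uniform in $\eps$. So the components of $\psi^\eps$ are bounded in the Schwartz space of $\R^N$. Where the cutoff is not locally $1$, they and their derivatives are $O(\eps^\infty)$, even after multiplication by polynomials. We use the same components on the graph of $\Phi_\eps$ and on that of $G_\eps$, and denote the resulting values of \eqref{eq:hess} by $\Hess_{\Phi_\eps}(\psi^\eps)$ and $\Hess_{G_\eps}(\psi^\eps)$.

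\emph{The Hessian of the model.} Where the cutoff is locally $1$, we have $\nabla_{\bar\ga}\psi^\eps=0$, because $f(w)$ is a CR function. Thus $\psi^\eps$ is divergence-free there, and $\Box\psi^\eps=2\eps^2R(\eps z)\psi^\eps$. Proposition~\ref{prop:product} gives
\[
\eps^{-2}\OO^\bullet\psi^\eps=2c_n'\prod_{j\neq1}\bigl(\Box+4(j-1)\tau\bigr)\bigl(R(\eps z)\psi^\eps\bigr).
\]
Let $f_0=f(t+i|z|^2)$. As $\eps\to0$, the tensor $R(\eps z)\psi^\eps$ tends to $f_0R(0)c$ and $\Box$ tends to the flat operator, which annihilates this limit. So the right-hand side tends to $-2c_n'4^n(n-1)!\,(\tau^nf_0)R(0)c$. By dominated convergence,
\begin{equation}
\label{eq:asym}
\Hess_{\Phi_\eps}(\psi^\eps)=C_n\,\eps^2\,\langle R(0)c,c\rangle\int_{\R^N}(\tau^nf_0)\overline{f_0}\,\varpi+o(\eps^2),
\end{equation}
with $C_n$ real and nonzero. The integral is positive by Plancherel's theorem in $t$, since $a$ is supported in $(1,2)$.

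\emph{Comparison.} On a graph $\Im w=G$, take the contact form $\Re(2i\partial r)$ with $r=\Im w-G$. By (M3), the integrand in \eqref{eq:hess} is then a quadratic differential expression in the components of $\psi$. Its coefficients are polynomials in the derivatives of $G$ and in the reciprocals of $1+G_t^2$ and of the determinant of the Levi matrix. On the support of $\psi^\eps$, the Levi matrices of $G_\eps$ and $\Phi_\eps$ stay near the identity. Since $G-\Phi$ vanishes to weight five, each derivative of $G_\eps-\Phi_\eps$ is bounded there by $\eps^3$ times a fixed polynomial. The Schwartz bounds now give
\[
\Hess_{G_\eps}(\psi^\eps)=\Hess_{\Phi_\eps}(\psi^\eps)+O(\eps^3).
\]
For small $\eps$ this has the sign of $C_n\langle R(0)c,c\rangle$, by \eqref{eq:asym}. Dilating back gives the required deformations of $J$.
\end{proof}

\begin{thm}
\label{thm:saddle}
Let $n\geq2$ and let $J\in\JJ$ be integrable. For any nonempty open set $U$, every $C^\infty$ neighbourhood of $J$ contains structures with $L>0$ and structures with $L<0$ that agree with $J$ outside $U$. If $J$ is not spherical, the Hessian of $L$ at $J$ has infinite index and infinite coindex.
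\end{thm}
\begin{proof}
At an integrable structure both $L$ and its first variation vanish. If the Chern--Moser tensor is nonzero somewhere in $U$, the first assertion follows from Proposition~\ref{prop:indef}. Deformations with disjoint supports are orthogonal for the Hessian, so the second assertion follows too.

Otherwise part of $U$ is CR equivalent to part of the quadric $\Im w=|z|^2$~\cite{CM}, which we may take to contain $0$. Replace that part by
\[
\Im w=|z|^2+\delta\,\zeta(z,t)\Re\bigl((z^1\bar z^2)^2\bigr).
\]
For small $\delta\neq0$ this gives an integrable structure on $M$ whose Chern--Moser tensor is nonzero at $0$. Its contact structure agrees with $H$ outside a compact subset of $U$. Gray's theorem~\cite{Gray} returns it to $H$ by an isotopy supported in $U$. We obtain integrable structures in $\JJ$ that agree with $J$ outside $U$ and tend to $J$ as $\delta\to0$. The first case applies to them.
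\end{proof}

\begin{lem}
\label{lem:insert}
Let $I$ be a critical local invariant. Let $J^\natural$ be a structure on $(\R^N,\theta_0)$ that equals $J_0$ outside a compact set and lies within distance $\delta>0$ of $J_0$. Put $A=\int_{\R^N}I(\theta_0,J^\natural)\varpi$. Given $(M,\theta,J)$ closed and a nonempty open set $U$, there are structures $J^{(0)},J^{(1)},\dots$, equal to $J$ outside $U$ and within distance $2\delta$ of $J$, such that
\[
\int_MI(\theta,J^{(k)})\varpi=\int_MI(\theta,J^{(0)})\varpi+kA .
\]
\end{lem}
\begin{proof}
Take a Darboux chart centred in $U$ in which $J=J_0$ at the origin. Interpolating along geodesics in a small ball gives $J^{(0)}$, within $\delta$ of $J$ and equal to $J_0$ in a smaller ball. Insert into that ball $k$ disjoint copies of $J^\natural$, obtained by dilations and left translations. These maps preserve $J_0$ and multiply $\theta_0$ by constants. Since $I$ is critical, each copy adds $A$ to the integral.
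\end{proof}

\begin{proof}[Proof of part (i) of the Main Theorem]
Fix $\delta>0$. Apply Theorem~\ref{thm:saddle} to a small ball in the round sphere. Use the Cayley transform, and a contact form equal to $\theta_0$ near that ball. By (M4) we obtain compactly supported modifications $J^\pm$ of $J_0$, within $\delta$ of $J_0$, with $\pm\int_{\R^N}Q(\theta_0,J^\pm)\varpi>0$.

Consider the set of $J'\in\JJ$ that equal $J$ outside $U$ and lie within $2\delta$ of $J$. By Lemma~\ref{lem:insert}, $L$ is unbounded above and below on this set. The set is connected by fibrewise geodesics, along which $L$ is continuous. So $L$ takes every real value on it.
\end{proof}

\section{Null Lagrangians and formal vector fields}
\label{sec:formal}

We now set up an argument that will be used twice. Let $E$ be a fibre bundle over $B=\R^N$, with vertical bundle $\VV$, and let $\Gamma$ be a pseudogroup of local bundle automorphisms of $E$. Let $\UU$ be a $\Gamma$-invariant open set of infinite jets of sections, defined by a condition on a finite jet. Forms on spaces of infinite jets are always of finite order. A map between such spaces is smooth if each finite jet of its value is a smooth function of a finite jet of its argument. \emph{Invariant} means $\Gamma$-invariant.

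Forms on $\UU$ split into bidegrees $(p,q)$, and $d=d_H+d_V$. A $(p,q)$-form assigns to a local section $\sigma$ a $p$-form on $B$, which is an alternating multilinear differential operator in $q$ variations $v_1,\dots,v_q$ of $\sigma$. The operator $d_H$ is the exterior derivative on $B$, and $d_V$ is the variation in $\sigma$. An $(N,0)$-form is a \emph{null Lagrangian} if its Euler--Lagrange expression vanishes. We assume:

\begin{enumerate}
\item[(A)] Each section $\sigma$ with jets in $\UU$ determines connections on $TB$ and $\sigma^*\VV$, invariantly and depending smoothly on a finite jet of $\sigma$.
\end{enumerate}

The next lemma is a standard descent argument; compare~\cite{AP}.

\begin{lem}
\label{lem:closed}
Every invariant null Lagrangian $\lambda$ is the $(N,0)$ part of a closed invariant $N$-form $\Lambda$ on $\UU$.
\end{lem}
\begin{proof}
We first show that an invariant $d_H$-closed $(p,q)$-form $\mu$, with $p<N$ and $q\geq1$, is $d_H$ of an invariant form; for $p=0$ this means $\mu=0$. Let $k$ be the total order of $\mu$ in $v_1,\dots,v_q$. Its principal symbol is a polynomial of degree $k$ in covectors $\xi_1,\dots,\xi_q$, with values in $\bigwedge^pT^*B\otimes(\VV^*)^{\otimes q}$. On symbols $d_H$ acts by exterior multiplication by $\xi_1+\dots+\xi_q$. This is the Koszul complex of $N$ independent linear forms, so it is exact for $p<N$. The same holds for its alternating part, which is a direct summand.

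By complete reducibility, a primitive of the symbol can be chosen by a linear map equivariant under the general linear groups of $TB$ and $\VV$. The connections in (A) turn this primitive into an invariant form $\mu'$ such that $\mu-d_H\mu'$ has order less than $k$. Induction on $k$ proves the claim.

Put $\lambda_0=\lambda$. Since $\lambda$ is null, covariant integration by parts gives an invariant $(N-1,1)$-form $\lambda_1$ with $d_V\lambda_0=-d_H\lambda_1$. If $d_V\lambda_{q-1}=-d_H\lambda_q$, then $d_Hd_V\lambda_q=0$. By the claim, $d_V\lambda_q=-d_H\lambda_{q+1}$ for an invariant $\lambda_{q+1}$ when $q<N$, and $d_V\lambda_N=0$. Take $\Lambda=\lambda_0+\dots+\lambda_N$.
\end{proof}

In both applications $\Gamma$ acts on a space $P$ of formal charts, transitively on jets of each finite order. The invariant forms on $P$ are then the continuous cochains $C^*(\fg)$ of the corresponding Lie algebra $\fg$ of formal vector fields~\cite{BH,Fu}. The group $K=U(n)$, with Lie algebra $\fk\subset\fg$, acts freely on $P$ by linear changes of chart. The invariant forms on $P/K$ are the relative cochains $C^*(\fg,K)$. We shall verify:

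\begin{enumerate}
\item[(B)] There are smooth $\Gamma$-equivariant maps $\iota\colon P/K\to\UU$ and $\nu\colon\UU\to P/K$ such that $\iota\circ\nu$ is smoothly and equivariantly homotopic to the identity.
\end{enumerate}

Given (A) and (B), the homotopy formula shows that the form in Lemma~\ref{lem:closed} satisfies
\begin{equation}
\label{eq:reduce}
\Lambda=\nu^*(\iota^*\Lambda)+d(\text{invariant form}),
\end{equation}
where $\iota^*\Lambda$ is a cocycle in $C^N(\fg,K)$.

\begin{lem}
\label{lem:relative}
If $H^q(\fg)=0$ for $0<q<N$, then $\dim H^N(\fg,K)\leq\dim H^N(\fg)$.
\end{lem}
\begin{proof}
A continuous $K$-equivariant projection $\fg\to\fk$ is a connection in the $K$-differential algebra $C^*(\fg)$. By Cartan's theorem~\cite[Chs.~5--6]{GS}, $H^*(\fg,K)$ is the cohomology of the Cartan model $(\Sym\fk^*\otimes C^*(\fg))^K$, where $\fk^*$ has degree two. Filtering by polynomial degree gives a spectral sequence with $E_1=(\Sym\fk^*)^K\otimes H^*(\fg)$, because $K$ is compact and connected. As $N$ is odd, the only term of total degree $N$ that can be nonzero is $H^N(\fg)$.
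\end{proof}

The following lemma is in the spirit of the vanishing theorems of Guillemin--Shnider~\cite{GSh}. We give a direct proof in the range we need.

\begin{lem}
\label{lem:poisson}
Let $\fg$ be the Poisson algebra of formal power series on $\R^{2n}$. Then $H^q(\fg)=0$ for $0<q\leq2n$, and $\dim H^{2n+1}(\fg)\leq1$.
\end{lem}
\begin{proof}
Let $\fn\subset\fg$ be the Heisenberg algebra of polynomials of degree at most one. Its centre acts trivially on $\fg$, and the abelian quotient $\fa=\fn/\R$ acts by the $2n$ partial derivatives. So the continuous dual $\fg'$ is a free module of rank one over $\Sym\fa$.

For $q\geq1$ the module $(\fg')^{\otimes q}$ is free as well, since a polynomial ring in $q$ vector variables is free over the polynomials in their sum. Hence its direct summand $C^q(\fg)$ is projective. The Koszul complex gives
\[
H^p(\fa;C^q(\fg))=0\quad(p\neq2n),\qquad H^{2n}(\fa;C^1(\fg))=\R .
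\]
For any $\fa$-module $Y$ there is an exact sequence $H^p(\fa;Y)\to H^p(\fn;Y)\to H^{p-1}(\fa;Y)$. Therefore, for $q\geq1$,
\begin{equation}
\label{eq:van}
H^p(\fn;C^q(\fg))=0\quad(p<2n),\qquad\dim H^{2n}(\fn;C^1(\fg))\leq1 .
\end{equation}

Form the semidirect product $\fn\ltimes\fg$ for the adjoint action. Its cochain complex is the direct sum of $C^*(\fn)$ and the total complex $\mathcal C$ of $C^p(\fn;C^q(\fg))$, $q\geq1$. By \eqref{eq:van}, $H^k(\mathcal C)=0$ for $k\leq2n$ and $\dim H^{2n+1}(\mathcal C)\leq1$.

The map $(b,f)\mapsto b+f$ is a Lie algebra homomorphism $\fn\ltimes\fg\to\fg$, and is left inverse to the inclusion of $\fg$. So restriction $H^k(\fn\ltimes\fg)\to H^k(\fg)$ is surjective. For $k\geq1$ it annihilates the summand $H^k(\fn)$. Thus $H^k(\fg)$ is a quotient of $H^k(\mathcal C)$.
\end{proof}

\section{Local invariants and proof of the Main Theorem}
\label{sec:proof}

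Let $E$ be the bundle over $(\R^N,\theta_0)$ whose sections are the structures $J$. Let $\Gamma$ consist of the local diffeomorphisms preserving $\theta_0$, and let $\UU$ be the whole jet space. A local invariant $I$ defines an invariant $(N,0)$-form $I\varpi$. Conversely, invariant objects on $\UU$ are defined on any $(M,\theta,J)$ by means of Darboux charts.

\begin{thm}
\label{thm:null}
If $I\varpi$ is a null Lagrangian, then $I=I(\theta_0,J_0)+\Div X$ for a vector-valued local invariant $X$.
\end{thm}
\begin{proof}
The Levi-Civita connection of $\theta^2+h$ induces, by orthogonal projection, a connection on $J^*\VV\subset\operatorname{End}H$. This gives (A).

Let $P$ be the space of infinite jets at $0$ of maps $\chi$ with $\chi^*\theta=\theta_0$. Then $\fg$ is the algebra of formal vector fields preserving $\theta_0$. Contraction with $\theta_0$ identifies it with the Poisson algebra of Lemma~\ref{lem:poisson}. Let $\iota(\chi)$ be the jet of $\chi_*J_0$ at $\chi(0)$. This depends only on the $K$-orbit of $\chi$.

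To define $\nu$, take a germ of $J$ at $p$ and a unitary frame of $H_p$. The frame and the exponential map of $\theta^2+h$ give a germ $y\colon\C^n\to B$ tangent to $H_p$. The form $y^*d\theta$ equals $d\theta_0$ at the origin. Moser's argument, with the linear path of forms and the radial homotopy operator, modifies $y$ canonically so that $y^*d\theta=d\theta_0$ near the origin. Then $y^*\theta=\theta_0|_{t=0}+df$ for a unique $f$ with $f(0)=0$. Let $\chi(z,t)$ be the image of $y(z)$ under the Reeb flow for time $t-f(z)$. Then $\chi^*\theta=\theta_0$.

Each step is equivariant under $\Gamma$ and under change of frame, and each finite jet of $\chi$ depends smoothly on a finite jet of $J$. So the $K$-orbit of $\chi$ defines $\nu$. The fibrewise geodesic from $J$ to $\chi_*J_0$ is the homotopy required in (B).

By Lemmas~\ref{lem:relative} and~\ref{lem:poisson}, $\dim H^N(\fg,K)\leq1$. The pullback of $\varpi$ to $P/K$ is a cocycle. It is not a coboundary, for otherwise $\nu$ would give a primitive of $\varpi$ on every closed contact manifold. So its class spans $H^N(\fg,K)$.

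Take $\Lambda$ from Lemma~\ref{lem:closed}, with $\lambda=I\varpi$. By \eqref{eq:reduce}, $\Lambda=c\varpi+d\mu$ for a constant $c$ and an invariant $2n$-form $\mu$ on $\UU$. Pull this back by the jet of $J$, and write the pullback of $\mu$ as $X\lrcorner\,\varpi$. This gives $I=c+\Div X$. Finally $X(\theta_0,J_0)$ is left-invariant on the Heisenberg group, hence divergence-free. So $c=I(\theta_0,J_0)$.
\end{proof}

\begin{proof}[Proof of part (ii) of the Main Theorem]
In a Darboux chart of $(M,\theta)$, every finite jet of a structure is the jet of some $J\in\JJ$. By hypothesis the first variation of $\int_MI\varpi$ vanishes at every $J$. So $I\varpi$ is a null Lagrangian, and Theorem~\ref{thm:null} applies. On any closed contact manifold the integral is then $c\int\varpi$. If it is also independent of $\theta$, rescaling $\theta$ shows that $c=0$.
\end{proof}

For critical invariants the conclusion can be sharpened to a dichotomy.

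\begin{cor}
Let $I$ be a critical local invariant. Either $I$ is the divergence of a vector-valued local invariant, or $J\mapsto\int_MI\varpi$ is unbounded for every closed $(M,\theta)$.
\end{cor}
\begin{proof}
If $\int_{\R^N}I(\theta_0,J^\natural)\varpi\neq0$ for some compactly supported modification $J^\natural$ of $J_0$, apply Lemma~\ref{lem:insert}. Otherwise $I\varpi$ is a null Lagrangian, since such modifications realize all finite jets. Then apply Theorem~\ref{thm:null}.
\end{proof}

\section{The integrable case}
\label{sec:integrable}

Theorem~\ref{thm:null} does not apply to an integral that is only known to be constant among integrable structures. Here we treat that case. Local invariants are now required to be defined only for integrable $J$, and to be smooth functions of finite jets of $\theta$ and of a local CR embedding.

\begin{thm}
\label{thm:CR}
Let $I$ be a local invariant of integrable pseudohermitian structures. Suppose that $\int I\varpi$ has the same value for all closed strictly convex hypersurfaces in $\C^{n+1}$ and all contact forms on them. Then $I=\Div X$, for a vector-valued local invariant $X$, on every locally embeddable strictly pseudoconvex CR manifold of dimension $2n+1$. In particular, if $n\geq2$ then $\int I\varpi=0$ on every closed strictly pseudoconvex CR manifold.
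\end{thm}
\begin{proof}
Let the sections of $E$ be the pairs $(e,m)$, where $e\colon B\to\C^{n+1}$ is a map and $m$ is a positive density on $B$. Let $\UU$ consist of the jets for which $e$ is an immersion with strictly pseudoconvex image. Such a pair determines an integrable $J$ and a unique contact form with positive Levi form and $|\varpi|=m$. Let $\Gamma$ be the product of the local diffeomorphisms of $B$ and the local biholomorphisms of $\C^{n+1}$. The bundle $e^*T\C^{n+1}$ is the sum of $TB$ and the line spanned by $i\,de(T)$, so the Tanaka--Webster connection gives (A).

After a biholomorphism, a strictly pseudoconvex germ is strictly convex, and it then extends to a closed strictly convex hypersurface. Strict convexity persists under small variations. So the hypothesis says that $I\varpi$ is a null Lagrangian on $\UU$.

Let $P$ consist of the pairs $(\chi,\Psi)$, where $\chi$ is a formal chart of $B$ and $\Psi$ is a formal holomorphic chart of $\C^{n+1}$. The group $K$ acts diagonally through the variable $z$. With $m_0=|\theta_0\wedge(d\theta_0)^n|$, let $\iota(\chi,\Psi)$ be the jet of $(\Psi\circ e_0\circ\chi^{-1},\chi_*m_0)$.

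To define $\nu$, take a jet of $(e,m)$ at $p$ and a unitary frame $Z_\al$. Let $\chi$ be the exponential chart of $\theta^2+h$ with $d\chi(\partial_t)=T$ and $d\chi(\partial_{z^\al})=Z_\al$ at $0$. In the Taylor series of $e\circ\chi$ in $(z,\bar z,t)$, set $\bar z=0$ and replace $t$ by $w$. The result $\Psi(z,w)$ is a formal holomorphic chart. The construction commutes with $\Gamma$ and with change of frame, so it defines $\nu$.

The map $\Psi^{-1}\circ e\circ\chi$ has the same $1$-jet at $0$ as $e_0$, and both have positive Levi form with respect to $dt$ there. When the $1$-jet is fixed, the Levi form is affine in the second derivatives. So the line segment from $(\Psi^{-1}\circ e\circ\chi,\chi^*m)$ to $(e_0,m_0)$ stays in $\UU$. Transporting it by $(\chi,\Psi)$ gives the homotopy in (B).

Write $W_k$ for the Lie algebra of complex formal vector fields in $k$ variables. The complexification of $\fg$ is $W_N\oplus W_{n+1}\oplus W_{n+1}$. Gelfand and Fuks proved that $H^q(W_k)=0$ for $0<q\leq2k$~\cite{GF,Fu}. Since $N<2(n+1)$, the K\"unneth formula gives $H^q(\fg)=0$ for $0<q\leq N$. By Lemma~\ref{lem:relative}, $H^N(\fg,K)=0$. Now \eqref{eq:reduce} shows that $\Lambda$ has an invariant primitive, and therefore $I=\Div X$.

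The Taylor series at a point of two local CR embeddings differ by a formal biholomorphism. So $X$ does not depend on the embedding, and is globally defined on any locally embeddable CR manifold. For $n\geq2$, closed strictly pseudoconvex CR manifolds are locally embeddable~\cite{B75}.
\end{proof}

\section{Concluding remarks}
\label{sec:remarks}

\subsection{Contact invariants}
Three invariants of the Rumin complex are known to be independent of $(\theta,J)$.

In dimension $4k-1$, Biquard--Herzlich--Rumin~\cite[\S9]{BHR} show that the eta function of the middle-degree operator $D*$ has at most a simple pole at $0$. Its residue is a contact invariant and is the integral of a universal pseudohermitian polynomial. Rumin--Seshadri~\cite{RS} show that the value $\kappa(0)$ of their torsion function has these two properties, in every dimension. Both papers prove vanishing in dimension three and leave the general case open.

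Ponge~\cite{P} shows that the noncommutative residues of the orthogonal projections onto the kernels of the Rumin differentials are contact invariants. Modulo smoothing operators, these projections are composed of the differentials, their adjoints and parametrices of the Rumin Laplacians. Their residue densities thus come from finitely many steps of the symbolic parametrix construction, and are local invariants in our sense.

Part (ii) of the Main Theorem applies to all three.

\begin{cor}
On every closed cooriented contact manifold, $\kappa(0)=0$ and Ponge's residues of the Rumin complex vanish. In dimension $4k-1$ the eta function of $D*$ is holomorphic at $0$, so the contact eta invariant is defined as its value there.
\end{cor}

\subsection{CR $Q$-curvature}
On a strictly pseudoconvex hypersurface in $\C^{n+1}$, the CR $Q$-curvature vanishes for a suitable contact form~\cite{FH}. Its integral is independent of the contact form, so Theorem~\ref{thm:CR} applies. Hence $Q$ is the divergence of a vector-valued local invariant in the integrable case. This gives another proof of Marugame's theorem for $n\geq2$.

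In the partially integrable case, the Main Theorem shows that $Q$ is not a divergence when $n\geq2$. It also shows that if $L+\int_MI\varpi$ is a contact invariant for some local invariant $I$, then it is identically zero.

By part (i), $L$ has no local extremum in the $C^0$ topology. By Theorem~\ref{thm:saddle}, it has none at an integrable structure in the $C^\infty$ topology. Our computation of the Hessian uses integrability, and so it does not decide the following.

\begin{question}
For $n\geq2$, can a nonintegrable $J$ be a local extremum of $L$ in the $C^\infty$ topology?
\end{question}

\end{document}
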